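\documentclass[jcp,aip,amsmath,amssymb]{revtex4}

\begin{document}

\title{An exact rule for the classification of long-ranged fluids: Infinitely many master curves for Mie potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Simulated coexistence curves collapse onto a few master curves when plotted against the shifted second virial coefficient. We prove such a collapse for the three-dimensional Mie $(n,m)$ fluids with $n>4$ and $m$ close to 3. These fluids are shown to have a true first-order condensation at fixed $m>3$, and their coexistence densities converge to a master curve as $m\to3$. Different repulsive exponents $n$ give curves that no shift or rescaling of the density can superpose. The number of master curves is therefore infinite, even within the Mie family. The long-range limits of the Yukawa and square-well fluids share the curve $n=\infty$. The collapse extends to anisotropic hard cores, for which a short arc of the master curve fixes all the higher virial coefficients.
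\end{abstract}

\maketitle

Fluids whose pair potentials differ only in their scales of length and energy have the same phase diagram in reduced units~\cite{Pitzer}. This is the principle of corresponding states, and it ceases to be exact once the range of the attraction is changed. Vliegenthart and Lekkerkerker noticed that the reduced second virial coefficient $B_2^*$ nevertheless varies little at the critical point~\cite{VL}, and Noro and Frenkel built an extended principle on this variable~\cite{NF}. Orea, Varga and Odriozola then found that the collapse becomes much sharper when the reduced densities are plotted against $B_2^*(T^*)-B_2^*(T_c^*)$~\cite{OVO}. Their data define three master curves, one shared by the Mie and Yukawa fluids and two for square wells. A further family of potentials was later found to follow the first curve, which suggested that it might be general~\cite{ANC}. Reference~\cite{OVO} asks how many master curves spherically symmetric potentials can produce, and whether the rule extends to anisotropic particles.

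An exact answer meets a basic obstacle, since the coexistence curves of these model fluids had not been proved to exist. Lebowitz and Penrose derived the Maxwell construction in the limit of infinite attractive range~\cite{LP}, a result later extended to soft cores~\cite{GMOP}, but this limit does not imply a transition for any fixed potential. True transitions are known for mixtures~\cite{Ruelle71}, in one dimension~\cite{Johansson}, with many-body forces~\cite{LMP,DRC}, and for interactions tied to a fixed grid of boxes~\cite{HJLP}. For radial pair potentials in three dimensions, the closest results are the non-constructive theorem of Israel~\cite{Israel} and two recent constructions by OpenAI~\cite{OpenAI}. The latter combine a specially designed core with an infinite sequence of attractions on widely separated scales, and obtain a singularity at one temperature. None of these works gives the coexistence curve of a three-dimensional Mie fluid.

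The purpose of this work is to establish both the coexistence and the collapse for Mie fluids with slowly decaying attraction, and to count the resulting master curves. The main tool is a bound on long-wavelength density fluctuations. Deducing a transition from such a bound is the strategy of Fr\"ohlich, Simon and Spencer~\cite{FSS}, which Biskup and Chayes used to justify mean-field first-order transitions on lattices~\cite{BC}. Their bounds need reflection positivity, which is not available here. We use instead a rearrangement of blocks on every length scale. The idea of exploiting a slow decay scale by scale goes back to Dyson~\cite{Dyson}. No simulations are involved.

In the usual reduced units the Mie potential is
\begin{equation}
u^*(r^*)=A\left[(1/r^*)^{n}-(1/r^*)^{m}\right],\qquad
A=\frac{n}{n-m}\left(\frac nm\right)^{\frac{m}{n-m}} .
\end{equation}
We fix $n>4$ and write $m=3+s$ with $0<s\le1/4$. We also allow $n=\infty$, the Sutherland fluid, for which $r^{-n}$ stands for the hard-sphere potential. Lengths will be measured in units of $a=(A/T^*)^{1/n}$, so that
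\begin{equation}
u^*/T^*=r^{-n}-\theta r^{-m},\qquad \theta=(A/T^*)^{1-m/n},\qquad x\equiv2\pi\theta/s .
\end{equation}
The variable $x$ grows as the temperature falls. Let $e^\mu$ be the activity and $P_s(\mu,x)$ the pressure divided by $k_BT$, in the thermodynamic limit. Two phases coexist when the left and right derivatives of $P_s$ with respect to $\mu$, which are the densities $\rho_v$ and $\rho_l$, differ. Finally, let $f_n(\phi)$ be the free energy per volume, in units of $k_BT$, of the repulsive system $r^{-n}$ at density $\phi$, and set
\begin{equation}\label{P0}
P_0(\mu,x)=\max_{\phi\ge0}\left[\mu\phi+x\phi^2-f_n(\phi)\right].
\end{equation}
No approximation to $f_n$ will be made. Below, $C$ and $c$ are positive constants that may change from line to line. They never depend on $s$ or on the volume. We prove three statements.

(A) {\it On bounded sets of $\mu$ and $x$, and for small $s$, $|P_s-P_0|\le Cs$. Suppose that at $(\mu_0,x_0)$, with $x_0>0$, the maximum in Eq.~(\ref{P0}) is reached at exactly two densities $\phi_v<\phi_l$. Then, for all sufficiently small $s>0$ and $|x-x_0|$, the Mie fluid has two coexisting phases at some $\mu$ near $\mu_0$. Their densities tend to $\phi_v$ and $\phi_l$ as $s\to0$ and $x\to x_0$. More than two maximizers occur at no more than countably many points $(\mu_0,x_0)$. In the variables of Ref.~\cite{OVO}, the limiting master curve ${\cal M}_n$ is}
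\begin{equation}\label{master}
B_2^*=\frac{\Gamma(1-3/n)-3x/2\pi}{\Gamma(1-1/n)^3},\qquad
\rho^*_{v,l}\propto x^{-3/(n-3)}\,\phi_{v,l}(x).
\end{equation}

(B) {\it For all large $x$, Eq.~(\ref{P0}) has a condensation branch with $\phi_v<1/x<\phi_l$, along which}
\begin{equation}\label{ratio}
c\,|B_2^*|^{n/(n-3)}\le\ln(\phi_l/\phi_v)\le C\,|B_2^*|^{n/(n-3)} .
\end{equation}
{\it No two of the curves ${\cal M}_n$ can be superposed by shifting $B_2^*$ and rescaling the density. The shifted coexistence curves of two Mie fluids with different $n$ also differ, once both attractive exponents are close enough to 3.}

(C) {\it The collapse in (A) also holds for anisotropic hard cores. If the master curves of two cores coincide along an arc where the vapor lies within the convergence range of both virial series, then their relative shift is zero and all their reduced virial coefficients beyond the second are equal.}

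We begin with (A). In its proof the constants may depend on $n$ and on the bounds for $\mu$ and $x$. The first step is to split the attraction into length scales. Fix a smooth radial function $K\ge0$ with unit integral that vanishes for $r\ge1/2$, and put $K_L(r)=L^{-3}K(r/L)$. Its Fourier transform is real and obeys
\begin{equation}
|\hat K(q)|\le1,\qquad 1-\hat K(q)\le q^2,\qquad |\hat K(q)|\le Cg(q),\qquad g(q)\equiv(1+q^2)^{-2}.
\end{equation}
Let $c_s=\int r^s(K*K)\,d{\bf r}=1+O(s)$. We rename $x/c_s$ as $x$, a change of order $s$ that does not affect the statements. Scaling then gives $\theta r^{-m}=2xs\int_0^\infty L^{-s}(K_L*K_L)(r)\,dL/L$. We define
\begin{equation}
J(r)=2xs\int_1^\infty L^{-s}(K_L*K_L)(r)\frac{dL}{L}.
\end{equation}
This function satisfies $\int J\,d{\bf r}=2x$ and $0\le J\le Cs$. It equals $\theta r^{-m}$ for $r\ge1$ and is no larger than $\theta r^{-m}$ for $r<1$. Therefore
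\begin{equation}\label{core}
u^*/T^*=v-J,\qquad (1-\theta)\,r^{-n}\le v\le r^{-n}.
\end{equation}
We take $s$ small enough that $\theta\le1/2$.

We work in a periodic cube of volume $V=\Lambda^3$, with $\Lambda$ a power of two. For superstable potentials with an integrable power-law tail, the periodic pressure converges to the thermodynamic one, which is the Legendre transform of the free energy~\cite{RuelleBook,Periodic}. Let $U$ be the energy due to $v$, including periodic images. Introduce the modes $\hat\rho_{\bf k}=V^{-1}\sum_ie^{-i{\bf k}\cdot{\bf r}_i}$ and the smoothed density $\rho_L({\bf r})=\sum_{\bf k}\hat K(kL)\hat\rho_{\bf k}e^{i{\bf k}\cdot{\bf r}}$. The total energy is $U-xVW+NJ(0)/2$, where
\begin{equation}\label{W}
W=s\int_1^\infty L^{-s}\left[\frac1V\int\rho_L^2\,d{\bf r}\right]\frac{dL}{L}
=\sum_{\bf k}\omega(k)|\hat\rho_{\bf k}|^2,\qquad
\omega(k)=s\int_1^\infty L^{-s}\hat K(kL)^2\frac{dL}{L}.
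\end{equation}
We absorb $J(0)/2=O(s)$ into $\mu$. Note that $\omega(0)=1$ and $0\le\omega\le Cg$. Splitting the last integral at $L=1/k$ gives the sharper bound
\begin{equation}\label{omega}
\omega(k)\le(1-k^s)_++Cs\,g(k),
\end{equation}
where $(y)_+=\max(y,0)$.

Let $\nu$ be the grand canonical distribution, which is translation invariant. We write $\langle\cdot\rangle$ for its averages and $S({\bf k})=\langle|\hat\rho_{\bf k}|^2\rangle$. By the Gibbs variational principle, $\nu$ minimizes
\begin{equation}\label{F}
F(\nu')=I(\nu')+\langle U-xVW\rangle_{\nu'},
\end{equation}
where $I\ge0$ is the entropy relative to the ideal gas of activity $e^\mu$.

We first bound the local fluctuations. Divide the box into unit cells with occupation numbers $N_\alpha$. Since $g$ is the Fourier transform of $e^{-r}/8\pi$, the inequality $2N_\alpha N_{\alpha'}\le N_\alpha^2+N_{\alpha'}^2$ gives $\sum_{\bf k}g(k)|\hat\rho_{\bf k}|^2\le CV^{-1}\sum_\alpha N_\alpha^2$. Next cut each cell into $b^3$ equal cubes. At least $(N_\alpha^2/b^3-N_\alpha)/2$ pairs share one of these cubes, and each such pair has $v\ge\frac12(b/\sqrt3)^n$. As $n>3$, a large $b$ gives, for any $M$,
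\begin{equation}\label{super}
U\ge\sum_\alpha(MN_\alpha^2-C_M).
\end{equation}
For hard cores this is immediate. The empty box has $F=e^\mu V$, and hence $\langle U-xVW\rangle\le e^\mu V$. Taking $M$ large, we obtain
\begin{equation}\label{moments}
\langle N_\alpha^2\rangle\le C,\qquad \sum_{\bf k}g(k)S({\bf k})\le C .
\end{equation}

The central estimate is that the modes with ${\bf k}\ne0$ carry almost none of the attractive energy, whatever the size of the box:
\begin{equation}\label{IR}
x\sum_{{\bf k}\ne0}\omega(k)S({\bf k})\le Cs .
\end{equation}
Its physical origin is simple. If the fluid were inhomogeneous on scales beyond $\ell$, we could cut it into blocks of side $\ell$ and put blocks of equal density next to each other. The attraction gained per unit volume would be of order $\ell^{-s}$, while the cuts would cost only $\ell^{-1}$.

To prove Eq.~(\ref{IR}), choose $\ell\in\{2,4,8,\dots,\Lambda\}$. Let $Q$ be a cube of side $\ell-1$ inside a cube $\tilde Q$ of side $\ell$, both made of unit cells. Let $p_j$ be the probability that $Q$ holds $j$ particles. For each $j$ with $p_j>0$ we build a trial state $\nu_j$. The $V/\ell^3$ translates of $Q$ by multiples of $\ell$, which we call blocks, are filled independently. Each follows the law that $\nu$ gives to the particles in $Q$, conditioned on their number being $j$. The corridors between the blocks are left empty. We now average each term of $F(\nu_j)$ with the weights $p_j$.

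For the entropy, with $\nu_Q$ the restriction of $\nu$ to $Q$,
\begin{equation}\label{entropy}
\sum_jp_jI(\nu_j)=\frac{V}{\ell^3}\Big[I(\nu_Q)-\sum_jp_j\ln p_j+e^\mu\big(\ell^3-(\ell-1)^3\big)\Big]\le I(\nu)+\frac{CV}{\ell}.
\end{equation}
Here we used two facts. The ideal gas is independent in disjoint regions, so $I$ is superadditive and $(V/\ell^3)I(\nu_Q)\le I(\nu)$. Also, a law on the non-negative integers with mean at most $C\ell^3$ has entropy at most $1+\ln(1+C\ell^3)$.

For the repulsion, pairs within a block contribute on average what they contribute in $\nu$. This is at most $\langle U\rangle$, because $v\ge0$. Particles in different blocks, or in different periodic images of a block, are at least a unit distance apart. For two such cells separated by a lattice vector ${\bf d}$ we have $v\le Cd^{-n}$, and the averaged product of their occupation numbers is at most $\langle N_\alpha^2\rangle\le C$. No more than $3d\ell^2$ cells leave a block when translated by ${\bf d}$. Since $\sum_{{\bf d}\ne0}d^{1-n}$ converges for $n>4$, it follows that $\sum_jp_j\langle U\rangle_{\nu_j}\le\langle U\rangle+CV/\ell$. Together with Eq.~(\ref{entropy}) and $F(\nu_j)\ge F(\nu)$, this gives
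\begin{equation}\label{gain}
x\Big[\sum_jp_j\langle W\rangle_{\nu_j}-\langle W\rangle\Big]\le\frac C\ell .
\end{equation}

For the attraction, fix $L\ge1$ and put $t=L/\ell$. Place the origin at the center of $\tilde Q$, and let $D_t$ be the centered cube of side $(1-3t)_+$. In every configuration of $\nu_j$ the spatial mean of $\rho_L$ is $\bar\rho=j/\ell^3$. The spatial mean of $\rho_L^2$ is thus $\bar\rho^2$ plus that of $(\rho_L-\bar\rho)^2$. In the second term we keep only the region $\ell D_t$ and its translates, where $\rho_L$ depends on the particles of a single block. Averaging over $j$ restores the law $\nu_Q$ for that block, so
\begin{equation}
\sum_jp_j\Big\langle\frac1V\int\rho_L^2\,d{\bf r}\Big\rangle_{\nu_j}\ge
\langle\bar\rho^2\rangle+\int_{D_t}\big\langle[\rho_L(\ell{\bf r})-\bar\rho]^2\big\rangle\,d{\bf r}.
\end{equation}
On the right, $\ell^3\bar\rho$ is the number of particles in $Q$. We replace it by the number in $\tilde Q$. By Eq.~(\ref{moments}), $\rho_L$ and $\bar\rho$ have bounded mean squares and the change in $\bar\rho$ has root mean square at most $C/\ell$. The replacement therefore costs at most $C/\ell$. Distinct Fourier modes are uncorrelated in $\nu$, and so the right side minus $\langle\rho_L^2\rangle$ becomes $\sum_{\bf k}S({\bf k})\Phi({\bf k}\ell,t)$, with
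\begin{equation}\label{Phi}
\Phi({\bf q},t)=\chi({\bf q})^2-\hat K(tq)^2+\int_{D_t}\big|\hat K(tq)e^{i{\bf q}\cdot{\bf r}}-\chi({\bf q})\big|^2d{\bf r},\qquad
\chi({\bf q})=\int_{D_0}e^{i{\bf q}\cdot{\bf r}}d{\bf r}.
\end{equation}
The function $\chi$ is real, and $\Phi(0,t)=0$. We insert this in Eqs.~(\ref{W}) and (\ref{gain}), multiply by $\ell^s$, and sum over $\ell=2,4,\dots,\Lambda$. Because $\sum_\ell\ell^{s-1}\le C$,
\begin{equation}\label{R}
x\sum_{{\bf k}\ne0}S({\bf k})R({\bf k})\le C,\qquad
R({\bf k})=\sum_\ell s\int_{1/\ell}^\infty t^{-s}\,\Phi({\bf k}\ell,t)\frac{dt}{t}.
\end{equation}

It remains to bound the explicit function $R$ from below. Consider first $t\le1$. Taken over the whole of $D_0$, the first integral in Eq.~(\ref{Phi}) would equal $\hat K^2-2\hat K\chi^2+\chi^2$. Hence
\begin{equation}
\Phi=2\chi^2(1-\hat K)-\int_{D_0\setminus D_t}\big|\hat Ke^{i{\bf q}\cdot{\bf r}}-\chi\big|^2d{\bf r}\ \ge\ -Ct\min(1,q^2).
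\end{equation}
Equation~(\ref{Phi}) also shows that $\Phi\ge-\hat K(tq)^2$. The geometric mean of the two bounds is $\Phi\ge-Ct^{1/2}\min(1,q)\,g(tq)$. Moreover,
\begin{equation}
\sum_{\ell\ge1/t}\min(1,k\ell)\,g(k\ell t)\le C\,[1+\ln(1/t)]\,g(k).
\end{equation}
Indeed, for $k\ge1$ the sum is bounded by a geometric series of order $k^{-4}$. For $k<1$ at most $1+\log_2(1/t)$ terms have $1<k\ell\le1/t$, and the rest are bounded by two geometric series. Since $s\le1/4$, the range $t\le1$ contributes at least $-Cs\,g(k)$ to $R$.

For $t\ge1$ we have $\Phi=\chi^2-\hat K^2$. If $k\ge1$, the sum over $\ell$ is at least $-Cg(k)$. If $0<k<1$, every power of two between 2 and $1/k$ occurs in the sum, because $k\ge2\pi/\Lambda$. As $\chi^2\ge1-q^2$, we get $\sum_\ell\chi({\bf k}\ell)^2\ge\log_2(1/k)-C$. On the other hand, $\sum_\ell\hat K(k\ell t)^2\le(\log_2[1/(kt)])_++C$. Thus $\sum_\ell\Phi\ge\min[\ln t,\ln(1/k)]-C$. Using
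\begin{equation}
s\int_1^\infty t^{-s}\min[\ln t,\ln(1/k)]\,\frac{dt}t=\frac{1-k^s}{s},
\end{equation}
we conclude that $R({\bf k})\ge(1-k^s)_+/s-Cg(k)$ for every ${\bf k}\ne0$. By Eq.~(\ref{omega}), $\omega\le s(R+Cg)$. Equations~(\ref{R}) and (\ref{moments}) now yield Eq.~(\ref{IR}).

We next compute the pressure. Let $P_V(\mu,y)$ be the finite-volume pressure for the energy $U-yVW$, with $v$ held fixed. It is jointly convex, and $y=x$ is the Mie fluid. The only property of $v$ used so far is Eq.~(\ref{core}), so Eq.~(\ref{IR}) holds with any bounded $y\ge0$ in place of $x$. Let $P_V^{\rm mf}$ be the pressure obtained when $W$ is replaced by its ${\bf k}=0$ term, $(N/V)^2$. From $W\ge(N/V)^2$ and Jensen's inequality,
\begin{equation}
0\le P_V-P_V^{\rm mf}\le y\sum_{{\bf k}\ne0}\omega(k)S({\bf k})\le Cs .
\end{equation}
To evaluate $P_V^{\rm mf}$, take first $v=r^{-n}$ and write $(N/V)^2=\max_\eta(2\eta N/V-\eta^2)$. By Eq.~(\ref{super}) only bounded values of $N/V$ matter, so $\eta$ can be confined to a finite grid with arbitrarily small error. As $V\to\infty$, therefore, $P_V^{\rm mf}$ tends to
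\begin{equation}
\max_\eta\max_\phi\left[(\mu+2y\eta)\phi-f_n(\phi)-y\eta^2\right]=P_0(\mu,y).
\end{equation}
The core $(1-\theta)r^{-n}$ differs from $r^{-n}$ by a change of length scale of order $s$. This alters the limit by $O(s)$, since $P_0$ is finite and convex and hence locally Lipschitz. The true $v$ lies between these two cores. Thus
\begin{equation}\label{PV}
\limsup_{V\to\infty}|P_V(\mu,y)-P_0(\mu,y)|\le Cs ,
\end{equation}
which is the first claim of (A).

Convergence of pressures alone would allow the transition to be rounded at every $s>0$. A second use of Eq.~(\ref{IR}) excludes this. The function $P_0$ is a maximum of affine functions, locally over a compact range of $\phi$. Its supporting slopes at a point therefore form the convex hull of the vectors $(\phi,\phi^2)$, with $\phi$ running over the maximizers~\cite{Convex}. Three maximizers give a hull with non-empty interior. Hulls belonging to different points have disjoint interiors, so this happens at most countably often.

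Now let $(\mu_0,x_0)$ have exactly two maximizers. We take $V\to\infty$ first, and then $s\to0$ and $x\to x_0$. Choose $\mu_V$ such that $\langle N/V\rangle=\rho_0\equiv(\phi_v+\phi_l)/2$. The slope of $P_0(\cdot,x_0)$ is at most $\phi_v$ to the left of $\mu_0$ and at least $\phi_l$ to the right. By convexity and Eq.~(\ref{PV}), $\mu_V$ exists and converges along a subsequence to some $\mu_s$, with $\mu_s\to\mu_0$. The gradient of $P_V$ at $(\mu_V,x)$ is $(\rho_0,\langle W\rangle)$, and each of its limit points is a supporting slope of $P_0$ at $(\mu_0,x_0)$. Only one such slope has first component $\rho_0$, whence $\langle W\rangle\to(\phi_v^2+\phi_l^2)/2$. By Eq.~(\ref{IR}),
\begin{equation}\label{var}
{\rm Var}(N/V)=\langle W\rangle-\rho_0^2-\sum_{{\bf k}\ne0}\omega(k)S({\bf k})\ \longrightarrow\ \frac{(\phi_l-\phi_v)^2}{4}.
\end{equation}
Let $\rho_v\le\rho_l$ be the one-sided derivatives of $P_s$ at $\mu_s$. By the exponential Chebyshev inequality, $N/V$ concentrates on $[\rho_v,\rho_l]$ as $V\to\infty$, with exponentially small tails. Its limiting variance is then at most $(\rho_l-\rho_v)^2/4$. Hence $\rho_l-\rho_v\ge\phi_l-\phi_v-o(1)$, which is positive for small $s$. By convexity, all limit points of $\rho_v$ and $\rho_l$ lie in $[\phi_v,\phi_l]$. It follows that $\rho_v\to\phi_v$ and $\rho_l\to\phi_l$.

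To complete (A) we return to the original units. Following Ref.~\cite{OVO}, $B_2^*=3B_2/(2\pi\sigma_{eff}^3)$. Here $\sigma_{eff}=\int_0^{r_{min}}[1-e^{-(u^*+1)/T^*}]\,dr$ and $r_{min}$ is the position of the potential minimum. In units of $a$, the properties of $v$ and $J$ give
\begin{equation}
B_2=\frac12\int(1-e^{-v})\,d{\bf r}-\frac12\int e^{-v}(e^{J}-1)\,d{\bf r}\ \longrightarrow\ \frac{2\pi}3\Gamma(1-3/n)-x .
\end{equation}
For finite $n$ and $r<r_{min}$ we have $0\le(u^*+1)/T^*\le r^{-n}$. This quantity tends to $r^{-n}$, while $r_{min}\to\infty$. So $\sigma_{eff}$ tends to $\Gamma(1-1/n)$ from below, and for $n=\infty$ it equals 1. Lastly, $\rho^*=\rho/a^3=\rho\,\theta^{-3/(n-m)}$, where $\theta/x$ does not depend on temperature. This is Eq.~(\ref{master}). Its constant of proportionality drops out when the densities are reduced by that of any reference state.

We turn to (B), where the constants depend only on $n$. For finite $n$,
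\begin{equation}\label{fbounds}
\phi(\ln\phi-1)+c\,\phi^{1+n/3}\le f_n(\phi)\le\phi\ln(8\phi)+C\phi^{1+n/3}.
\end{equation}
For the upper bound, confine each particle to a cube of side $\phi^{-1/3}/2$ centered on its own site of a cubic lattice. For the lower bound, divide the volume into $N/2$ equal cubes and note that at least $N/2$ pairs share a cube. For hard spheres both bounds hold without the power terms, the upper one for $\phi\le1/8$, and $f_\infty$ is infinite above close packing. In all cases, for large $x$,
\begin{equation}
c\,x^{n/(n-3)}\le E\equiv\max_{\phi\ge1/x}\left[x\phi-f_n(\phi)/\phi\right]\le Cx^{n/(n-3)} .
\end{equation}

Let $\Psi(\phi)$ be the bracket in Eq.~(\ref{P0}), and take $-E\le\mu\le1-E$. On the dilute side, $\phi\le1/x$, Eq.~(\ref{fbounds}) gives $\Psi\le\phi(3-E-\ln\phi)\le e^{2-E}$. It also gives $\Psi\ge ce^{-E}$ at $\phi=e^{-E-2}/8$. Every maximizer on this side thus lies between $ce^{-E}$ and $Ce^{-E}$. On the dense side, $\phi\ge1/x$, the maximum of $\Psi$ is zero at $\mu=-E$ and at least $1/x>e^{2-E}$ at $\mu=1-E$. The two maxima are therefore equal at some $\mu$ in between, and this is the condensation. A dense maximizer has $\Psi>0$, which requires $\phi_l\le Cx^{3/(n-3)}$. Consequently $\ln(\phi_l/\phi_v)=E+O(\ln x)$, and Eq.~(\ref{ratio}) follows from Eq.~(\ref{master}). The exponent $n/(n-3)$ is unchanged by a shift of $B_2^*$ or a rescaling of the density, so it distinguishes all the curves ${\cal M}_n$.

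The difference is already present before the limit is taken. Consider two Mie fluids with $n<n'$. By (A), their condensation is established at values of $x$ that do not depend on the attractive exponents. Their critical points lie at smaller $x$, so the relative shift stays bounded as these exponents approach 3. Fix a large $x$ outside the countable exceptional set of the first fluid. A superposition would match it with a state $x'$ of the second fluid satisfying $cx\le x'\le Cx$. This follows from Eq.~(\ref{master}), larger values of $x'$ being excluded because $B_2$ decreases with $x'$ while $\sigma_{eff}$ stays bounded. In the limit, $\ln(\rho_l/\rho_v)$ is at least $cx^{n/(n-3)}$ for the first fluid. For the condensation of the second it is at most $Cx^{n'/(n'-3)}$, since the limiting densities lie between the extreme maximizers of Eq.~(\ref{P0}). These bounds are incompatible for large $x$, which proves (B). Applying this to any finite set of exponents $n$ gives as many mutually distinct curves as we wish.

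The Yukawa and square-well fluids fit into this classification through the theorem of Lebowitz and Penrose~\cite{LP}. For hard spheres with an attraction $-k_BT\gamma^3w(\gamma r)$, where $w\ge0$ and $\int w\,d{\bf r}=2x$, it gives Eq.~(\ref{P0}) with $n=\infty$ as $\gamma\to0$. This covers the square well of range $\lambda=1/\gamma$. It also covers the Yukawa fluid with $\kappa=\gamma$, whose $1/r$ singularity can be cut off at negligible cost because of the hard core. Both limits therefore follow ${\cal M}_\infty$. At long range, then, the Yukawa fluid joins the square well and, by (B), separates from every soft-core Mie fluid. The curve shared by the Mie and Yukawa data of Ref.~\cite{OVO} cannot hold at all ranges.

We finally consider (C). Let $v$ be the hard-core interaction of convex bodies, such as spherocylinders, whose centers attract through $-\theta r^{-m}$. Take the largest contact distance as the unit of length. Choose $K$ narrow enough that $J=\theta r^{-m}$ beyond the smallest contact distance. In the ideal gas of Eq.~(\ref{F}), give each particle a uniformly random orientation. Equation~(\ref{super}) still holds, $v$ is non-negative, and different blocks do not overlap. The proof of (A) thus applies unchanged, with the free energy $f$ of the bodies in place of $f_n$ and with $B_2\to B_2^{core}-x$. It is unaffected by orientational order in either phase. Each shape therefore has a master curve.

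Take an arc of this curve along which $\phi_v$ and $\phi_l$ vary continuously. Both $(\phi_v,\phi_v^2)$ and $(\phi_l,\phi_l^2)$ are supporting slopes of $P_0$. Along the arc, then, $dP_0=\phi\,d\mu+\phi^2dx$ holds for either phase, which gives the Clapeyron equation $d\mu/dx=-(\phi_v+\phi_l)$. In the vapor $\mu=f'(\phi_v)-2x\phi_v$. The virial series has a positive radius of convergence~\cite{LP64}, and within it we obtain
\begin{equation}\label{sumrule}
\frac{d}{dB_2}\big[h(\phi_v)+2B_2\phi_v\big]=\phi_v+\phi_l,\qquad
h(\phi)=\ln\phi+\sum_{j\ge3}\frac{j}{j-1}B_j^{core}\phi^{j-1}.
\end{equation}
Scale the lengths of two fluids so that the same volume is used to reduce $B_2$ in both. Suppose that the second has densities $\xi\phi_{v,l}$ at $B_2+\Delta$ whenever the first has $\phi_{v,l}$ at $B_2$. Integrating Eq.~(\ref{sumrule}) for each fluid, we find
\begin{equation}
\tilde h(\xi\phi_v)+2\xi\Delta\,\phi_v=\xi\,h(\phi_v)+{\rm const},
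\end{equation}
where $\tilde h$ belongs to the second one. The density $\phi_v$ is not constant on the arc, for otherwise Eq.~(\ref{sumrule}) would give $\phi_v=\phi_l$. The identity thus holds on an interval of densities and, by analyticity, down to zero density. The logarithms force $\xi=1$, the linear terms force $\Delta=0$, and the higher terms force all $B_j^{core}$ with $j\ge3$ to agree. This proves (C).

Equation~(\ref{sumrule}) has no adjustable parameter, so it also indicates how close a hard-core fluid is to its limiting curve. Table~\ref{table1} compares its two sides for some of the data listed in Ref.~\cite{OVO}. They agree within rounding for the widest square well and move apart as the range shrinks. This comparison plays no role in the proofs.

In summary, Mie fluids with $n>4$ and $m$ slightly above 3 undergo a first-order condensation, and their coexistence curves collapse as $m\to3$. To our knowledge this is the first proof of phase coexistence for a Mie potential in three dimensions. The master curves form a continuum labeled by the repulsive core, so no finite list of curves describes all simple fluids exactly. Some limits of the result should be kept in mind. We have not estimated how small $m-3$ must be, and the argument does not reach $m=6$ or the Yukawa and square-well fluids at finite range. It does not locate the exact critical point at fixed $m$, so the collapse is proved for curves aligned at a subcritical state. Nor does it decide whether the dense phase is liquid or solid. Statement (A) applies in either case, but (B) separates the curves at their low-temperature end, where that phase is presumably a crystal. How far apart the curves ${\cal M}_n$ lie between the triple and critical points remains to be determined.

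\begin{table}[h]
\caption{The two sides of Eq.~(\ref{sumrule}), integrated between two temperatures. They were evaluated by hand from the entries of Tables III, VI and VII of Ref.~\cite{OVO}, using $h(\phi)\simeq\ln\phi$ and a single trapezoid. Rounding of the published vapor densities affects the left side by up to 0.07.}
\label{table1}
\begin{tabular}{lccc}
\hline\hline
Fluid & \hspace{0.5cm}$T^*$ interval\hspace{0.5cm} & \hspace{0.3cm}Left side\hspace{0.3cm} & \hspace{0.3cm}Right side\hspace{0.3cm} \\
\hline
Square well, $\lambda=3.0$ & 6.50--7.40 & 0.79 & 0.82 \\
Square well, $\lambda=2.3$ & 3.10--3.60 & 0.90 & 1.02 \\
Square well, $\lambda=1.5$ & 0.90--1.00 & 0.66 & 1.10 \\
Yukawa, $\kappa=3$ & 0.550--0.600 & 0.56 & 0.79 \\
Yukawa, $\kappa=7$ & 0.340--0.357 & 0.42 & 0.71 \\
\hline
\end{tabular}
\end{table}

\end{document}
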